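\documentclass[a4paper,UKenglish]{lipics-v2019}

\title{$\text{FO} = \text{TrPTL}$ for Mazurkiewicz traces, and a
Krohn--Rhodes theorem for asynchronous automata}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{FO = TrPTL, and an asynchronous Krohn--Rhodes theorem}
\authorrunning{Claude}
\Copyright{Claude}
\keywords{Mazurkiewicz traces, expressive completeness, asynchronous
automata, cascade products}
\nolinenumbers
\hideLIPIcs

\usepackage{amsmath,amssymb}

\newcommand{\Proc}{\mathcal{P}}
\newcommand{\loc}{\mathsf{loc}}
\newcommand{\fo}{\textup{FO}}
\newcommand{\Un}[1]{\mathbin{\mathsf{U}_{#1}}}
\newcommand{\Si}[1]{\mathbin{\mathsf{S}_{#1}}}
\newcommand{\TU}[1]{\mathbin{\mathcal{U}_{#1}}}
\newcommand{\First}[1]{\mathsf{first}_{#1}\,}
\newcommand{\Nx}[1]{\mathsf{N}_{#1}}
\newcommand{\on}[1]{\mathsf{on}_{#1}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\True}{\mathit{true}}
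\newcommand{\False}{\mathit{false}}
\newcommand{\down}{{\downarrow}}
\newcommand{\val}{\mathsf{val}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}

\begin{document}

\maketitle

\begin{abstract}
  We prove that Thiagarajan's temporal logic TrPTL [LICS 1994] defines all
  first-order properties of finite and infinite Mazurkiewicz traces, and that
  every first-order definable language of finite traces is accepted by a
  counter-free deterministic asynchronous automaton. The second result is a
  case of a Krohn--Rhodes theorem: over any distributed alphabet, a morphism
  into a finite monoid $M$ is computed by a local cascade of two-state resets
  and simple groups dividing $M$. Adsul, Gastin, Sarkar and Weil
  [CONCUR 2020] obtained such a decomposition for acyclic architectures and
  left the general case open. We use Fortin's quantifier elimination for
  monotone relations to reduce first-order logic to comparisons between the
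  two ends of a path. In a trace, a bounded counter on a single process decides
  each comparison.
\end{abstract}

\section{Introduction}

Over words, first-order logic ($\fo$) has the same expressive power as linear
temporal logic \cite{Kamp68,GPSS80} and, for finite words, as counter-free
automata \cite{Sch65,MP71} and cascades of two-state resets \cite{KR65}.
Much work has gone into extending these equivalences to Mazurkiewicz traces,
which describe the runs of finitely many processes synchronizing on shared
actions. The algebraic side is well understood: a language of finite traces
is $\fo$-definable if and only if it is recognized by a finite aperiodic
monoid \cite{GRS92,EM96}. Difficulties arise when the modalities or the
automata have to respect the distribution into processes.

On the logical side, Thiagarajan introduced TrPTL \cite{Thi94}, which has
next and until modalities for each process. Its formulas translate into
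$\fo$, and the converse has been an open problem since the 1990s (see
\cite{MT96,TW02,DG06}). Expressive completeness was established for other
logics: global ones, evaluated at arbitrary configurations \cite{TW02,DG02},
and local ones, evaluated at events \cite{AS02,DG06}. The closest result is
that of Diekert and Gastin \cite{DG06}. It covers a process-based future
logic which can jump from any event to the first event of a given process in
its causal future. This jump is not a modality of TrPTL. Several chains of
synchronizations may lead to the target process, and one has to know which of
them arrives first.

The same obstacle appears for automata. By Zielonka's theorem \cite{Zie87},
every recognizable trace language is accepted by a deterministic asynchronous
automaton. General constructions let the processes find out which of them has
the most recent information about another one, as in the gossip automaton of
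Mukund and Sohoni \cite{MS97}. No counter-free automaton can do this. Adsul
and Sohoni \cite{AS04} showed that $\fo$-definable languages are accepted by
counter-free asynchronous automata running on top of the gossip automaton,
which leaves the question of whether the gossip automaton can be removed.

Adsul, Gastin, Sarkar and Weil \cite{AGSW20,AGSW22} asked more generally for
a common extension of the theorems of Zielonka and of Krohn and Rhodes. Can
every morphism from traces into a finite monoid $M$ be computed by a
\emph{local cascade}, each component of which sits on one process and is a
two-state reset or a simple group dividing $M$? They proved this for acyclic
architectures. For arbitrary architectures, a decomposition using the gossip
automaton was given in \cite{AGSW22b}. Adsul, Gastin, Kulkarni and Weil
\cite{AGKW24} then showed that local cascades accept all recognizable
languages. Their construction uses modular counting, so it may introduce
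groups even when $M$ is aperiodic.

\subparagraph{Contribution.}
We give positive answers to these questions, over every distributed alphabet.
\begin{itemize}
\item TrPTL is expressively complete for $\fo$ over finite and infinite
  traces (Theorem~\ref{thm:trptl}).
\item Every morphism into a finite monoid $M$ is computed by a local cascade
  of resets and simple groups dividing $M$ (Theorem~\ref{thm:kr}).
\item In particular, the $\fo$-definable languages of finite traces are
  exactly those accepted by counter-free asynchronous automata
  (Corollary~\ref{cor:aperiodic}).
\end{itemize}
We are not aware of an earlier proof of any of the three statements.

The starting point is Fortin's proof of the three-variable property for
linear orders with interval-preserving relations \cite{For19}, which extends
work with Bollig and Gastin on message sequence charts \cite{BFG21}. Its idea
is to use a family of monotone relations closed under composition and
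converse. The constraints on a quantified variable are then intervals, and
intervals have a common point as soon as they meet pairwise. This eliminates
quantifiers, at the price of \emph{loop} formulas, which relate the end of a
path to its start. Fortin suggested that the method might lead to expressively
complete temporal logics in restricted settings.
Lemmas~\ref{lem:closure} and~\ref{lem:converse} and
Theorem~\ref{thm:normal} adapt it to traces.

The main new step is Lemma~\ref{lem:loop}, which removes loops. A monotone
path from a process to itself matches the $j$-th element of one definable set
with the $j$-th element of another. Earlier constructions compare paths by
guessing colours \cite{BFG21} or by modular counting \cite{AGKW24}. We keep
track of the \emph{difference} between the two ranks. In a trace it is bounded
by the length of the path, and a bounded counter is counter-free. The counter
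plays the same role as the number of pending messages in a bounded channel
(see, e.g., \cite{Kus03}).

The resulting formulas move in both directions along processes. To remove one
direction, we let each process summarize what it does between two meetings
with another. Such summaries are familiar from acyclic architectures
\cite{KM13,AGSW22}. Here the induction follows the syntax tree of a formula,
so the architecture is arbitrary.

\subparagraph{Outline.}
Section~\ref{sec:traces} contains the definitions. Section~\ref{sec:paths}
introduces a two-way local logic and its monotone paths, and eliminates loops.
Section~\ref{sec:logic} deals with TrPTL and Section~\ref{sec:cascades} with
cascades. Section~\ref{sec:conclusion} lists some remaining questions.

\section{Traces, logics and automata}\label{sec:traces}

\subparagraph{Traces.}
Fix a finite set $\Proc$ of processes, a finite alphabet $\Sigma$, and a
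nonempty set $\loc(a) \subseteq \Proc$ for each $a \in \Sigma$. Consider a
partial order $t = (E,\le,\lambda)$ labelled by $\lambda : E \to \Sigma$. Let
$E_p = \{e \in E \mid p \in \loc(\lambda(e))\}$ be the set of
\emph{$p$-events}, and $\le_p$ the restriction of $\le$ to $E_p$. We call $t$
a \emph{trace} if each $\le_p$ is linear, $\le$ is the transitive closure of
$\bigcup_p {\le_p}$, and $\down e = \{e' \mid e' \le e\}$ is finite for all
$e$. Thus each $E_p$ is finite or of order type $\omega$.

Finite traces form a monoid, the quotient of $\Sigma^*$ by the equations
$ab = ba$ for $\loc(a) \cap \loc(b) = \emptyset$. Formulas of $\fo$ are built
from $a(x)$ and $x \le y$, with variables ranging over events. Until the end
of Section~\ref{sec:logic}, equivalence of formulas refers to all traces,
finite or infinite.

\subparagraph{The logic TrPTL.}
We follow \cite{Thi94,MT96}, without atomic propositions:
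\[
  \varphi ::= \True \mid \lnot\varphi \mid \varphi \lor \varphi \mid
  \langle a \rangle_p\, \varphi \mid \varphi \TU p \varphi
  \qquad (p \in \Proc,\ a \in \Sigma,\ p \in \loc(a)) \, .
\]
Formulas are evaluated at finite downward closed sets $C \subseteq E$. Let
$e_1 < e_2 < \cdots$ be the $p$-events, let $V_0 = \emptyset$ and
$V_i = \down e_i$, and let $j = |C \cap E_p|$. Then
\begin{itemize}
\item $C \models \langle a \rangle_p\, \varphi$ if $e_{j+1}$ exists, is
  labelled $a$, and $V_{j+1} \models \varphi$;
\item $C \models \varphi \TU p \psi$ if there is $k \ge j$ with
  $V_k \models \psi$ and $V_i \models \varphi$ for all $j \le i < k$.
\end{itemize}
A trace satisfies $\varphi$ if $\emptyset \models \varphi$. The evaluation
only visits $\emptyset$ and sets of the form $\down e$, so every TrPTL formula
translates into an $\fo$ sentence.

\subparagraph{Asynchronous automata and local cascades.}
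A (deterministic) \emph{asynchronous automaton} has a finite set of states
for each process. A letter $a$ updates the states of the processes in
$\loc(a)$ as a function of these states, and leaves the others unchanged.
There is an initial global state and a set of accepting global states. A
finite monoid is \emph{aperiodic} if it satisfies $x^n = x^{n+1}$ for some
$n$, or equivalently if all its subgroups are trivial. An automaton is
\emph{counter-free} if its transition monoid is aperiodic. For an asynchronous
automaton, we mean the transition monoid on all global states.

A \emph{local cascade} \cite{AGSW20} is a finite sequence of deterministic
finite automata, called \emph{components}, each located at a process. On a
letter $a$, only the components located in $\loc(a)$ move. The input of such
a component consists of $a$ and of the states, before the move, of the earlier
components located in $\loc(a)$. Grouping the components by process gives an
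asynchronous automaton. A \emph{reset} is a two-state component on which each
input acts as the identity or as a constant. A \emph{$G$-component}, for a
finite group $G$, has state set $G$, and each input acts as a right
multiplication. A cascade \emph{computes} a function on finite traces if the
value at $t$ is determined by the global state reached on $t$ from the initial
state.

\begin{example}\label{ex:triangle}
  Let $\loc(a) = \{p,q\}$, $\loc(b) = \{p,r\}$ and $\loc(c) = \{q,r\}$.
  For large $n$, a counter-free asynchronous automaton reaches the same state
  on $(ab)^n$ and $(ab)^{n+1}$. Since $b$ does not involve $q$ and $a$ does
  not involve $r$, both $q$ and $r$ have the same state after $(ab)^n$ as
  after $(ab)^n a$. If they now perform $c$, they cannot tell which of them
  met $p$ last. So our automata will have to work without this information.
\end{example}

\subparagraph{Results on words.}
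We use the following classical facts. Words are finite or of length $\omega$.
The \emph{$r$-type} of a word is its class for the relation ``satisfies the
same $\fo$ sentences of quantifier rank at most $r$''. There are finitely many
$r$-types, and each is $\fo$-definable.
\begin{description}
\item[(W1)] An $\fo$ formula with one free variable is equivalent over words
  to a temporal formula with strict until and strict since \cite{Kamp68}.
\item[(W2)] For each $\fo$ sentence, some temporal formula with strict until
  only holds exactly at the positions that start a suffix satisfying the
  sentence \cite{GPSS80,DG08}.
\item[(W3)] A language of finite words accepted by a counter-free automaton
  is $\fo$-definable \cite{Sch65,MP71}.
\item[(W4)] If $\tau_i$ is the $r$-type of $w_i$, then the $r$-type of a
  finite or infinite concatenation $w_1w_2\cdots$ is determined by the
  $r$-type of the word $\tau_1\tau_2\cdots$. This is the usual composition of
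  Ehrenfeucht--Fra\"iss\'e strategies.
\end{description}

\section{Local temporal logic and monotone paths}\label{sec:paths}

\subparagraph{Local formulas.}
\emph{Local formulas} are evaluated at events:
\[
  \alpha ::= a \mid \lnot\alpha \mid \alpha \lor \alpha \mid
  \alpha \Un p \alpha \mid \alpha \Si p \alpha \mid \First p \alpha \, .
\]
We have $e \models a$ if $\lambda(e) = a$. We have
$e \models \alpha \Un p \beta$ if $e \in E_p$, some $p$-event $e' > e$
satisfies $\beta$, and all $p$-events strictly between $e$ and $e'$ satisfy
$\alpha$. The modality $\Si p$ is symmetric, with $e' < e$. Both are false
outside $E_p$. Finally, $\First p \alpha$ holds if $E_p$ is nonempty and its
least event satisfies $\alpha$. This does not depend on the current event, and
we call boolean combinations of formulas $\First p \alpha$ \emph{local
sentences}. For instance, the local sentence
$\bigvee_p \First p (\alpha \lor \True \Un p \alpha)$ says that some event
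satisfies $\alpha$. We write $\on p$ for the disjunction of the letters $a$
with $p \in \loc(a)$.

A \emph{future formula} uses only letters, boolean connectives and the
modalities $\Un p$. A \emph{future sentence} is a boolean combination of
formulas $\First p \alpha$ where $\alpha$ is a future formula.

Given a tuple $\bar\alpha$ of formulas, let $t_p[\bar\alpha]$ be the word
whose positions are the $p$-events, each labelled by the truth values of
$\bar\alpha$. A set of events, given for every trace, is \emph{definable} if
one local formula defines it in all traces. By (W1), a set of $p$-events is
definable whenever it is defined by an $\fo$ formula in $t_p[\bar\alpha]$, for
some local formulas $\bar\alpha$.

\subparagraph{Monotone paths.}
A \emph{step} on process $p$ is a tuple $s = (p,\bowtie,\alpha,\beta)$, where
${\bowtie} \in \{<,\le,>,\ge\}$ and $\alpha,\beta$ are local formulas. It is
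\emph{forward} if ${\bowtie} \in \{<,\le\}$, and \emph{backward} otherwise.
The \emph{candidates} of a $p$-event $e$ are the $p$-events $e'$ such that
$e \bowtie e'$ and $e' \models \beta$. The step denotes a partial function,
defined on the $p$-events that satisfy $\alpha$ and have a candidate. It
returns the nearest candidate: the least one for a forward step, and the
greatest one for a backward step. For example,
$\id_p = (p,\le,\True,\True)$ is the identity on $E_p$.

A \emph{path from $p$ to $q$} is a nonempty sequence $f = s_1 \cdots s_k$ of
steps, with $s_1$ on $p$ and $s_k$ on $q$. It denotes the partial function
from $E_p$ to $E_q$ that applies $s_1,\ldots,s_k$ in this order. In
particular, a path can change process only at an event shared by the two
processes. We write $f \cdot g$ for $f$ followed by $g$. The \emph{fibres} of
$f$ are the sets $f^{-1}(y)$ for $y \in \im f$.

\begin{lemma}\label{lem:closure}
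  Let $f$ be a path from $p$ to $q$.
  \begin{enumerate}
  \item If $x \le x'$ are in $\dom f$, then $f(x) \le f(x')$.
  \item The sets $\dom f$ and $\im f$ are definable.
  \item There is a path $f^-$ from $q$ to $p$ such that, in every trace,
    $\dom f^- = \im f$ and $f^-(y) = \min f^{-1}(y)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Steps are monotone, which gives the first part. By (W1), the image and the
  preimage of a definable set under a step are definable. The second part
  follows by induction on the length of $f$.

  For the third part, start with a step $s = (p,\bowtie,\alpha,\beta)$. By
  (W1), there are local formulas $\iota$ defining $\im s$, and $\zeta$
  defining the set $Z$ of the minima of the fibres of $s$. We take
  $s^- = (p,\bowtie^{-1},\iota,\zeta)$. Let $y \in \im s$ and
  $z = \min s^{-1}(y)$. Then $z$ is a candidate of $y$ for $s^-$. Suppose that
  another candidate $z'$ is nearer to $y$. For the step $s$, every candidate
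  of $z'$ is a candidate of $z$, and $y$ is one of them. As $z' \in \dom s$,
  we get $s(z') = y$. This is impossible, since $Z$ has only one element in
  each fibre. Hence $s^-(y) = z$.

  Now let $f = g \cdot s$. Strengthening the source test of $s$ by a formula
  for $\im g$ does not change $f$, so assume $\dom s \subseteq \im g$. Then
  $f^{-1}(y)$ is the union of the nonempty sets $g^{-1}(w)$ for
  $w \in s^{-1}(y)$. By monotonicity, these sets are ordered in the same way
  as the events $w$. So $f^- = s^- \cdot g^-$ is suitable.
\end{proof}

\subparagraph{Comparisons.}
Let $f$ be a path from $p$ to $q$, and ${\bowtie} \in \{<,\le,>,\ge\}$. The
\emph{comparison} $[f(x) \bowtie y]$ holds if $x \in \dom f$, $y \in E_q$ and
$f(x) \bowtie y$. The path in a comparison can be moved to the other variable.

\begin{lemma}\label{lem:converse}
  For every path $f$ from $p$ to $q$ and every $\bowtie$, there is a path $g$
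  from $q$ to $p$ such that, for $x \in \dom f$ and $y \in E_q$, the comparison
  $[f(x) \bowtie y]$ is equivalent to $[g(y) \le x]$ if
  ${\bowtie} \in \{>,\ge\}$, and to $\lnot[g(y) \le x]$ otherwise.
\end{lemma}

\begin{proof}
  Since $E_q$ is a chain, the second case follows from the first by negation.
  Let ${\bowtie} \in \{>,\ge\}$, let $\iota$ define $\im f$, and put
  $g = (q,\bowtie^{-1},\True,\iota) \cdot f^-$. The first step of $g$ sends
  $y$ to the least $y' \in \im f$ with $y' \bowtie y$. If there is no such
  $y'$, both comparisons are false. Otherwise $f(x) \bowtie y$ is equivalent
  to $f(x) \ge y'$, and by monotonicity to $x \ge f^-(y')$.
\end{proof}

\subparagraph{Eliminating loops.}
A comparison whose two variables coincide is the analogue of a loop formula
in \cite{For19}. Over traces, it adds nothing to local formulas.

\begin{lemma}\label{lem:loop}
  Every comparison $[f(x) \bowtie x]$ is equivalent to a local formula.
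\end{lemma}

\begin{proof}
  Let $f$ end on process $q$. Replacing $f$ by $\id_q \cdot f$, we may assume
  that $f = s_1 \cdots s_k$ is a path from $q$ to $q$. Let $I = \im f$, and
  let $K = \im f^-$ be the set of the minima of the fibres. By
  Lemma~\ref{lem:closure}, these subsets of $E_q$ are definable, and $f$
  restricts to an increasing bijection from $K$ to $I$. For $e \in E_q$, put
  \[
    d(e) = |K \cap \down e| - |I \cap \down e| \, .
  \]
  If $e \in \dom f$, then $f(e)$ is the $j$-th element of $I$, where
  $j = |K \cap \down e|$. Therefore
  \begin{equation}\label{eq:sign}
    f(e) \le e \iff d(e) \le 0 \, , \qquad
    f(e) = e \iff d(e) = 0 \text{ and } e \in I \, .
  \end{equation}

  We claim that $|d(e)| \le k$ for all $e \in E_q$. Let $D = \down e$, and say
  that $x \in K$ \emph{crosses} if exactly one of $x$ and $f(x)$ is in $D$.
  Since $f$ is a bijection from $K$ to $I$, the number of crossing elements
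  is at least $|d(e)|$. Let $x$ cross, and put $x_0 = x$ and
  $x_i = s_i(x_{i-1})$. Choose $i$ such that exactly one of $x_{i-1}$ and
  $x_i$ is in $D$, and write $s_i = (p,\bowtie',\alpha,\beta)$. The set
  $E_p \cap D$ is an initial segment of $E_p$.
  \begin{itemize}
  \item If $s_i$ is forward, then $x_{i-1} \in D$ and $x_i \notin D$. So $x_i$
    is the least event of $E_p \setminus D$ satisfying $\beta$.
  \item If $s_i$ is backward, then $x_{i-1} \notin D$ and $x_i \in D$. So
    $x_i$ is the greatest event of $E_p \cap D$ satisfying $\beta$.
  \end{itemize}
  In both cases, $i$ and $D$ determine $x_i$. They then determine $f(x)$, and
  hence $x$, because $f$ is injective on $K$. So at most $k$ elements cross,
  as claimed.

  Consider the automaton with states $-k,\ldots,k$ and a sink. It starts in
  $0$ and reads the $q$-events in order. It adds $1$ on $K \setminus I$,
  subtracts $1$ on $I \setminus K$, and goes to the sink if it leaves the
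  range. By the claim, its state after $e$ is $d(e)$. This automaton is
  counter-free. Indeed, a word of total increment $0$ fixes some states and
  sends the others to the sink, so it acts idempotently. For any other word
  $u$, the word $u^{2k+1}$ sends all states to the sink. By (W3) and (W1), the
  sets $\{e \in E_q \mid d(e) = j\}$ are definable. Together with
  \eqref{eq:sign} and a formula for $\dom f$, this expresses all four
  comparisons.
\end{proof}

\begin{example}
  Over the alphabet of Example~\ref{ex:triangle}, each process alternates
  between its two letters both in $(abc)^\omega$ and in $(acb)^\omega$. Let
  \[
    f = \id_p \cdot (q,<,a,c) \cdot (r,<,c,b) \cdot (p,>,b,a) \, .
  \]
  In both traces, $K$ is the set of all $a$-events. In $(abc)^\omega$, the
  path leads to the next $a$-event, so $I$ misses the first one and $d = 1$
  everywhere. In $(acb)^\omega$, it returns to its starting point and $d = 0$.
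\end{example}

\section{TrPTL is expressively equivalent to FO}\label{sec:logic}

We can now state the counterpart for traces of the normal form
of~\cite{For19}.

\begin{theorem}\label{thm:normal}
  Every $\fo$ formula $\Phi$ is equivalent to a boolean combination of local
  sentences, local formulas $\alpha(x)$ and comparisons $[f(x) \bowtie y]$,
  where $x$ and $y$ range over the free variables of $\Phi$.
\end{theorem}

With Lemma~\ref{lem:loop}, this gives the following at once.

\begin{corollary}\label{cor:twoway}
  Every $\fo$ formula with one free variable is equivalent to a local formula,
  and every $\fo$ sentence to a local sentence.
\end{corollary}

For sentences, the past modalities can then be removed, which yields our first
main result.

\begin{theorem}\label{thm:trptl}
  Over finite and infinite traces, $\fo$ sentences, future sentences and TrPTL
  formulas define the same languages.
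\end{theorem}

We prove the two theorems in turn.

\subparagraph{Eliminating quantifiers.}
The argument is Fortin's: the constraints on a quantified variable are
intervals of a chain, so it is enough to intersect them two at a time.

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
  We have $x \le y$ if and only if
  $x = z_0 \le_{p_1} z_1 \le_{p_2} \cdots \le_{p_n} z_n = y$ for some events
  $z_i$ and processes $p_i$, with $n \ge 1$. A shortest such sequence uses each
  process at most once, so $n \le |\Proc|$ suffices. We may thus assume that
  the atomic formulas of $\Phi$ are $a(x)$ and $x \le_p y$. The latter is
  $[\id_p(x) \le y]$. We argue by induction, and only the case
  $\Phi = \exists y.\,\Psi$ requires work.

  Take the boolean combination given for $\Psi$. By Lemmas~\ref{lem:closure},
  \ref{lem:converse} and~\ref{lem:loop}, we can rewrite it so that $y$ occurs
  only in local formulas $\alpha(y)$ and in comparisons $[f(x) \bowtie y]$
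  where $x$ is another variable. If $f$ ends on $q$, the negation of such a
  comparison says that $x \notin \dom f$, or $y \notin E_q$, or
  $[f(x) \bowtie' y]$ for the complementary relation $\bowtie'$. So we can also
  assume that these comparisons occur positively.

  Pass to disjunctive normal form, distinguish cases on the label of $y$, and
  move the conjuncts without $y$ out of the quantifier. It remains to treat
  \begin{equation}\label{eq:exists}
    \exists y.\ \beta(y) \land
    \bigwedge_{1 \le i \le n} [f_i(x_i) \bowtie_i y] \, ,
  \end{equation}
  where $\beta$ implies some letter $a$. If $n = 0$, this is equivalent to a
  local sentence. Suppose $n \ge 1$, and let $f_i$ end on $q_i$. If some $q_i$
  is not in $\loc(a)$, then \eqref{eq:exists} is false. Otherwise, the set $X$
  defined by $\beta$ is a chain contained in every $E_{q_i}$. Put
  \[
    g_i = f_i \cdot (q_i,\bowtie_i,\True,\beta) \, , \qquad
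    X_i = \{y \in X \mid [f_i(x_i) \bowtie_i y]\} \, .
  \]
  The set $X_i$ is nonempty if and only if $x_i \in \dom g_i$. In that case,
  it is the final segment of $X$ starting at $g_i(x_i)$ if
  ${\bowtie_i} \in \{<,\le\}$, and the initial segment of $X$ ending at
  $g_i(x_i)$ otherwise. Hence \eqref{eq:exists} holds if and only if
  \begin{itemize}
  \item $x_i \in \dom g_i$ for all $i$, and
  \item $g_i(x_i) \le g_j(x_j)$ whenever ${\bowtie_i} \in \{<,\le\}$ and
    ${\bowtie_j} \in \{>,\ge\}$.
  \end{itemize}
  The conditions of the first kind are local formulas. Assume that they hold.
  Then $g_j(x_j) \in X \subseteq E_{q_i}$. Let $h_i$ be the path given by
  Lemma~\ref{lem:converse} for $g_i$ and $\le$. The condition
  $g_i(x_i) \le g_j(x_j)$ is equivalent to
  $\lnot[(g_j \cdot h_i)(x_j) \le x_i]$, which has the required form.
\end{proof}

\subparagraph{Eliminating the past.}
We show that all navigation towards the past can be transferred to a single
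process, where (W2) removes it.

\begin{lemma}\label{lem:past}
  Every local sentence is equivalent to a future sentence.
\end{lemma}

\begin{proof}
  We start with an observation.
  \begin{description}
  \item[$(\ast)$] If $\bar\theta$ are future formulas, every $\fo$ sentence
    about $t_q[\bar\theta]$ is equivalent to a future sentence.
  \end{description}
  Indeed, if $E_q \neq \emptyset$ we apply (W2) at the first $q$-event, and
  the case $E_q = \emptyset$ is detected by $\lnot \First q \True$.

  A \emph{$p$-description} of a local formula $\alpha$ consists of future
  formulas $\bar\theta$ and an $\fo$ formula $\Psi(x)$ about
  $t_p[\bar\theta]$ that agrees with $\alpha$ at all $p$-events of all traces.
  We allow future sentences to occur in $\Psi$ as propositional constants. We
  prove by induction that every local formula has a $p$-description for every
  $p$. The lemma is obtained in the case of $\First q \alpha$.

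  Letters are future formulas, and boolean connectives are immediate. Consider
  $\First q \alpha$. Using a $q$-description of $\alpha$, it becomes an $\fo$
  sentence about some $t_q[\bar\theta]$, with constants. Distinguishing cases
  on the values of the constants and applying $(\ast)$, we obtain an equivalent
  future sentence. This is also a $p$-description for every $p$.

  Now let $\gamma$ be $\alpha \Un q \beta$ or $\alpha \Si q \beta$.
  Substituting $q$-descriptions of $\alpha$ and $\beta$ into the definition of
  the modality gives a $q$-description $(\bar\theta,\Psi)$ of $\gamma$. Let
  $p \neq q$. By a case distinction, we may fix the values of the constants in
  $\Psi$. Since $\gamma$ is false outside $E_q$, we only have to describe it
  at the events $e_1 < e_2 < \cdots$ of $E_p \cap E_q$. Cut the word
  $t_q[\bar\theta]$ just before each of them:
  \[
    t_q[\bar\theta] = w_0 w_1 w_2 \cdots \, ,
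    \qquad \text{where $w_i$ starts at $e_i$ for $i \ge 1$.}
  \]
  The factor $w_0$ may be empty, and the last factor, if there is one, may be
  infinite. Choose $r$ so that the truth of $\Psi$ at a position depends only
  on the $r$-types of the prefix before it and of the suffix starting at it.
  Let $\tau_i$ be the $r$-type of $w_i$. By (W4), for each $r$-type $\tau$
  there is an $\fo$ formula $\Psi_\tau(x)$ such that, when $\tau_0 = \tau$,
  \[
    e_i \models \gamma \quad\iff\quad
    \Psi_\tau \text{ holds at position $i$ of } \tau_1\tau_2\cdots \, .
  \]

  The condition $\tau_0 = \tau$ is an $\fo$ property of
  $t_q[\bar\theta,\on p]$, hence a future sentence by $(\ast)$. For $i \ge 1$,
  the condition $\tau_i = \sigma$ is an $\fo$ property of the suffix of
  $t_q[\bar\theta,\on p]$ starting at $e_i$. By (W2), it is expressed at $e_i$
  by a future formula $\chi_\sigma$. So $\tau_1\tau_2\cdots$ is obtained from
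  $t_p[\bar\chi,\on q]$ by keeping the positions that satisfy $\on q$.
  Relativize each $\Psi_\tau$ to these positions, conjoin it with $\on q(x)$
  and with the constant ``$\tau_0 = \tau$'', and take the disjunction over
  $\tau$. The result is a $p$-description of $\gamma$.
\end{proof}

\subparagraph{Translation into TrPTL.}
The last step is a change of syntax.

\begin{proof}[Proof of Theorem~\ref{thm:trptl}]
  TrPTL translates into $\fo$, and $\fo$ sentences translate into future
  sentences by Corollary~\ref{cor:twoway} and Lemma~\ref{lem:past}. For a
  future formula $\alpha$ and a letter $a$, we define a TrPTL formula
  $\alpha^a$ such that, for all events $e$ labelled $a$, we have
  $e \models \alpha$ if and only if $\down e \models \alpha^a$. Given these
  formulas for $\alpha$, put
  \[
    \Nx p \alpha = \bigvee_{b \,:\, p \in \loc(b)}
    \langle b \rangle_p\, \alpha^b \, .
  \]
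  This holds at $C$ if and only if the first $p$-event outside $C$ exists and
  satisfies $\alpha$.

  Let $b^a$ be $\True$ if $b = a$, and $\False$ otherwise. The translation
  commutes with boolean connectives. Let $(\alpha \Un p \beta)^a$ be
  $(\Nx p \alpha) \TU p (\Nx p \beta)$ if $p \in \loc(a)$, and $\False$
  otherwise. Correctness follows by induction from the definition of $\TU p$.
  Finally, a trace satisfies $\First p \alpha$ if and only if
  $\emptyset \models \Nx p \alpha$.
\end{proof}

\begin{remark}
  The formulas we obtain pass from one process to another only at shared
  events, so they lie in the \emph{connected} fragment of TrPTL \cite{MT96}.
  Note also that Lemma~\ref{lem:past} does not extend from sentences to
  formulas. Over the alphabet of Example~\ref{ex:triangle}, the $c$-events of
  $c(ab)^\omega$ and $c(ba)^\omega$ satisfy the same future formulas.
\end{remark}

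\section{A Krohn--Rhodes theorem for local cascades}\label{sec:cascades}

In this section, traces are finite. A group \emph{divides} a finite monoid if
it is a quotient of one of its subgroups, that is, of a subsemigroup which is
a group. Simple groups are nontrivial by convention.

\begin{theorem}\label{thm:kr}
  Every morphism $\eta$ from the trace monoid into a finite monoid $M$ is
  computed by a local cascade in which each component is a reset, or a
  $G$-component for a simple group $G$ dividing $M$.
\end{theorem}

The aperiodic case reads as follows.

\begin{corollary}\label{cor:aperiodic}
  For a language $L$ of finite traces, the following are equivalent.
  \begin{enumerate}
  \item $L$ is $\fo$-definable.
  \item $L$ is accepted by a local cascade of resets.
  \item $L$ is accepted by a counter-free asynchronous automaton.
  \item $L$ is a boolean combination of properties ``the last $p$-event exists
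    and satisfies $\alpha$'', where $\alpha$ uses only letters, boolean
    connectives and the modalities $\Si q$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  By \cite{GRS92,EM96}, the first condition holds if and only if $L$ is
  recognized by a finite aperiodic monoid. No simple group divides such a
  monoid, so Theorem~\ref{thm:kr} gives $1 \Rightarrow 2$. The same
  characterization gives $3 \Rightarrow 1$.

  For $2 \Rightarrow 3$, iterate a word $u$ from any global state. Once the
  states of the first $i$ components are fixed by $u$, the next reset receives
  the same inputs in every iteration. They act as the identity or as a
  constant, so its state is fixed after one more iteration. With $n$
  components, $u^n$ and $u^{n+1}$ therefore act in the same way.

  Finally, $1 \Leftrightarrow 4$ is Theorem~\ref{thm:trptl} applied to
  reversed finite traces.
\end{proof}

Fix $\eta$ and $M$. To prove Theorem~\ref{thm:kr}, we extend local formulas
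with products along processes, express $\eta$ in the extended logic, and
translate that logic into cascades.

\subparagraph{Admissible monoids and queries.}
Call a finite monoid \emph{admissible} if every simple group dividing it
divides $M$. Recall that if a simple group divides a finite group $G$ with a
normal subgroup $G_0$, then it divides $G_0$ or $G/G_0$. Hence admissible
monoids are closed under direct products. They are also closed under
submonoids, and they include $M$ and all aperiodic monoids.

For a monoid $N$, let $N^\flat$ be the monoid of those maps $N \to N$ that are
right multiplications or constants. The constants form an ideal of
idempotents, so a nontrivial subgroup of $N^\flat$ contains none of them and
embeds in $N$. Thus $N^\flat$ is admissible whenever $N$ is.

We represent a position in a finite word over $\Theta$ by the \emph{split}
$(u,c,v) \in \Theta^* \times \Theta \times \Theta^*$ at this position. A
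\emph{query} is a set of splits for which membership depends only on
$(h(u),c,h(v))$, for some morphism $h$ into an admissible monoid. Taking
products, we can always use one morphism for finitely many queries. The next
lemma is the standard block product construction \cite{RT89}.

\begin{lemma}\label{lem:block}
  Let $Q_1,\ldots,Q_k$ be queries over $\Theta$, and $Q$ a query over
  $\{0,1\}^k$. For $w \in \Theta^*$, let $w'$ be obtained by labelling each
  position with the truth values of $Q_1,\ldots,Q_k$. The set of splits of
  words $w$ such that $Q$ holds at the same position of $w'$ is a query.
\end{lemma}

\begin{proof}
  Let $h : \Theta^* \to N$ be a morphism for the $Q_i$, so that the new label
  at $(u,c,v)$ is a function $\rho(h(u),c,h(v))$. Let $g$ be a morphism into
  $N'$ for $Q$. For $w \in \Theta^*$ and $l,r \in N$, relabel each split
  $(u,c,v)$ of $w$ by $\rho(l\,h(u),c,h(v)\,r)$, and let $F_w(l,r)$ be the
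  image of the resulting word under $g$. Then
  \[
    F_{uv}(l,r) = F_u(l,h(v)\,r)\; F_v(l\,h(u),r) \, ,
  \]
  so $H(w) = (h(w),F_w)$ defines a morphism onto a finite monoid. The truth of
  $Q$ at the position $(u,c,v)$ is determined by $F_u(1,h(cv))$,
  $\rho(h(u),c,h(v))$ and $F_v(h(uc),1)$, hence by $(H(u),c,H(v))$.

  It remains to check that $H(\Theta^*)$ is admissible. Let $G$ be a subgroup,
  with identity $(n,J)$; in particular $n^2 = n$. The first projection maps $G$
  onto a subgroup of $N$, and its kernel $G_0$ consists of elements $(n,F)$.
  By the displayed rule, $(n,F) \mapsto (F(ln,nr))_{l,r \in N}$ is a semigroup
  morphism from $G_0$ into a power of $N'$. It is injective, because
  $(n,F) = (n,J)(n,F)(n,J)$ gives $F(l,r) = J(l,nr)\,F(ln,nr)\,J(ln,r)$. So a
  simple group dividing $G$ divides $N$ or $N'$.
\end{proof}

\emph{Extended formulas} are built from letters using boolean connectives, the
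operators $\mathsf{first}_p$, and operators $Q_p(\alpha_1,\ldots,\alpha_k)$,
where $Q$ is a query over $\{0,1\}^k$. The formula $Q_p(\bar\alpha)$ holds at
$e$ if $e \in E_p$ and the split of $t_p[\bar\alpha]$ at $e$ belongs to $Q$.
\emph{Extended sentences} are boolean combinations of extended formulas
$\First p \alpha$.

Until and since are queries. For instance, $\alpha \Un p \beta$ is decided by
the first later $p$-event satisfying $\beta \lor \lnot\alpha$, which a
three-element aperiodic monoid keeps track of. So local formulas are extended
formulas. Apply Corollary~\ref{cor:twoway} to the alphabet
$\Sigma \times \{0,1\}^k$, with $\loc$ given by the first coordinate, and
substitute extended formulas for the extra bits. This gives:
\begin{description}
\item[$(\ast\ast)$] An $\fo$ formula with at most one free variable, in which
  extended formulas occur as unary predicates, is equivalent to an extended
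  formula, or to an extended sentence if it has no free variable.
\end{description}

\subparagraph{Expressing the morphism.}
We factorize a trace along the events of one process after another. Inductions
on the processes of this kind also underlie \cite{AGSW22b,AGKW24}.

\begin{lemma}\label{lem:morphism}
  For each $m \in M$, some extended sentence defines $\eta^{-1}(m)$.
\end{lemma}

\begin{proof}
  For $B \subseteq E$, let $\eta(B)$ be the image of the word obtained by
  listing $B$ in an order compatible with $\le$. The choice of the order does
  not matter, since incomparable events have commuting labels.

  Let $\Proc = \{1,\ldots,n\}$. We define equivalence relations
  $\sim_0,\ldots,\sim_n$ on $E$. The relation $\sim_0$ relates all events. We
  let $x \sim_i y$ if $x \sim_{i-1} y$ and, for all $i$-events
  $z \sim_{i-1} x$, we have $x \le z$ if and only if $y \le z$. These relations
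  are $\fo$-definable. By induction, their classes are convex: if
  $x \le z \le y$ and $x \sim_i y$, then $x \sim_i z$. Moreover, a class of
  $\sim_i$ contains at most one $j$-event for each $j \le i$.

  Let $\val_i(x) = \eta(B)$, where $B$ is the $\sim_i$-class of $x$. We show by
  downward induction on $i$ that the predicates $\val_i(x) = m$ are extended
  formulas. The classes of $\sim_n$ have at most $n$ events. So $\val_n$ is
  $\fo$-definable, and $(\ast\ast)$ applies.

  Let $B$ be a class of $\sim_{i-1}$, with $i$-events $e_1 < \cdots < e_k$. By
  convexity, they are consecutive in $E_i$. Let $B_j$ be the set of $x \in B$
  such that $j$ is the least index with $x \le e_j$, and let $B'$ be the rest
  of $B$. The $\sim_i$-classes inside $B$ are the sets $B_j \ni e_j$, and $B'$
  if it is nonempty. Listing $B_1,\ldots,B_k,B'$ in this order is compatible
  with $\le$, so
  \begin{equation}\label{eq:product}
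    \eta(B) = \val_i(e_1) \cdots \val_i(e_k) \cdot \eta(B') \, .
  \end{equation}

  Put $\pi(e_j) = \val_i(e_1) \cdots \val_i(e_j)$. The function $\pi$ is
  computed along process $i$ by an automaton with state set $M$. An event $e$
  acts as the constant $\val_i(e)$ if it is the first $i$-event of its
  $\sim_{i-1}$-class, and as right multiplication by $\val_i(e)$ otherwise.
  The inputs of this automaton are given by extended formulas, by induction
  and $(\ast\ast)$. Its transition monoid is contained in $M^\flat$. So the
  predicates $\pi(e) = m$ are extended formulas.

  By \eqref{eq:product}, $\val_{i-1}$ is $\fo$-definable from $\pi$ and
  $\val_i$: multiply the value of $\pi$ at the last $i$-event of $B$ by the
  value of $\val_i$ on $B'$, where a missing factor counts as $1$. Now
  $(\ast\ast)$ completes the induction. Finally, $\eta(t)$ is the value of
  $\val_0$ at any event, or $1$ if $t$ is empty, and we apply $(\ast\ast)$ once
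  more.
\end{proof}

\subparagraph{Translation into cascades.}
Call a local cascade \emph{admissible} if each of its components has an
admissible transition monoid. The next proof mirrors that of
Lemma~\ref{lem:past}.

\begin{lemma}\label{lem:cascade}
  The truth value of every extended sentence is computed by an admissible
  cascade.
\end{lemma}

\begin{proof}
  In the run of a cascade on $t$, the \emph{record} of an event $e$ consists of
  $\lambda(e)$ and of the states, just before $e$, of all components located
  in $\loc(\lambda(e))$. The \emph{$p$-log} is the word of the records of the
  $p$-events. A component appended to the cascade at process $p$ reads exactly
  the $p$-log.

  A \emph{$p$-implementation} of an extended formula $\alpha$ is an admissible
  cascade, together with a query $Q^z$ over records for each global state $z$,
  such that the following holds. If the run on $t$ ends in $z$, then a
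  $p$-event $e$ satisfies $\alpha$ if and only if the split of the $p$-log at
  $e$ is in $Q^z$. Adding admissible components that the existing ones ignore
  preserves implementations, since the old records and final states are
  projections of the new ones. In particular, finitely many implementations can
  be assumed to share their cascade. We prove by induction that every extended
  formula has a $p$-implementation for every $p$. Letters and boolean
  connectives are immediate.

  Consider $\First q \alpha$. Take a $q$-implementation of $\alpha$, and one
  morphism $h$ into an admissible monoid $N$ for all its queries. Append two
  components at $q$. The first stores the first letter of the $q$-log, if any,
  and is counter-free. The second reads the state of the first, and multiplies
  the images under $h$ of all the later letters. Its transition monoid embeds
  in $N$. The final global state now determines the truth of
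  $\First q \alpha$. This yields a $p$-implementation for every $p$, with
  trivial queries. It also proves the lemma once the induction is complete.

  Consider $\gamma = Q_q(\alpha_1,\ldots,\alpha_k)$. Take $q$-implementations
  of the $\alpha_i$ over a common cascade. Applying Lemma~\ref{lem:block} for
  each final state gives a $q$-implementation of $\gamma$. Let $h$ be a
  morphism into an admissible monoid $N$ for all its queries, and let
  $p \neq q$. Call the events of $E_p \cap E_q$ \emph{shared}. The label of an
  event tells whether it is shared.

  Append at $q$ a component with state set $N$ and initial state $1$. It
  returns to $1$ at each shared event. At any other $q$-event, it multiplies
  its state by $h(c)$, where $c$ is the old record of the event. Its transition
  monoid is contained in $N^\flat$. The new record of a shared event $e$
  consists of its old record $c_e$ and of the state $n_e$ of this component
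  just before $e$. Define a morphism $h'$ on new records, sending the record of
  a shared event $e$ to $n_e\,h(c_e)$, and all other records to $1$.

  Let $e$ be shared. Let $(u,c_e,v)$ be the split of the old $q$-log at $e$,
  and $(u',c',v')$ the split of the new $p$-log at $e$. If $n$ is the final
  state of the new component, then
  \[
    h(u) = h'(u')\, n_e \qquad\text{and}\qquad h(v) = h'(v')\, n \, .
  \]
  So, for a given final global state, the truth of $\gamma$ at $e$ depends
  only on $(h'(u'),c',h'(v'))$. At the other $p$-events, $\gamma$ is false.
  This is a $p$-implementation of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kr}]
  Apply Lemmas~\ref{lem:morphism} and~\ref{lem:cascade} to each $m \in M$, and
  put the cascades one after the other. We get an admissible cascade computing
  $\eta$.

  The Krohn--Rhodes theorem \cite{KR65} states that the state of a
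  deterministic finite word automaton is computed by a cascade of resets and
  $G$-components, where the groups $G$ are simple and divide its transition
  monoid. Replace each component by such a cascade, located entirely at the
  same process. A later component that used to read its state can read the
  states of all the replacing components, and decode it from them. So the
  result is a local cascade computing $\eta$. By admissibility, its groups
  divide $M$.
\end{proof}

\begin{remark}
  The question in \cite{AGSW20,AGSW22} is phrased for a monoid $M$ acting on a
  finite set $X$. Add resets that never move and store a point $x \in X$.
  Sending the global state reached on $t$ to $x \cdot \eta(t)$ then maps an
  invariant set of global states onto $X$, and commutes with the action of
  every letter. This is a covering in the usual sense of Krohn--Rhodes theory.
  As in Zielonka's theorem, we assign no value to the unreachable global
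  states.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

Over traces, Fortin's quantifier elimination leaves only loops that a bounded
counter on one process can decide. It follows that until modalities along
processes suffice for all first-order sentences, so TrPTL is expressively
complete. It also follows that a recognizable trace language has a distributed
implementation using no simple group beyond those dividing its syntactic
monoid.

All our translations are effective, but they apply the classical theorems on
words many times, and we have not tried to bound their cost. One may ask how
large a counter-free asynchronous automaton has to be, compared with an
unrestricted one for the same language. Another question is whether
Corollary~\ref{cor:aperiodic} has a counterpart for deterministic Muller
asynchronous automata on infinite traces.

\end{document}
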